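\documentclass[11pt,reqno]{amsart}
\usepackage[margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\pa}{\partial}
\newcommand{\lam}{\lambda}
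\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\les}{\lesssim}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}}

\title[Blowup for the 3D Zakharov system]{Asymptotically Self-Similar Blowup for the 3D Zakharov System from Smooth Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the scalar Zakharov system on $\R^3$ has smooth finite-energy solutions that blow up in finite time. They realize the supersonic Langmuir collapse predicted in the 1970s: the spatial scale is $(T-t)^{2/3}$, and a positive amount of mass concentrates at a point. Finitely many collapse points, the mass absorbed at each of them, and a smooth background can be prescribed, on both $\R^3$ and $\TT^3$. We first construct a profile for a limiting model in which one rate is infinite, with a normalization like that used by J.~Chen for 3D Euler, and then lift it to the full system. The proof is analytic and requires no spectral assumption.
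\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the Zakharov system
\begin{equation}\label{eq:Z}
 i\pa_t u+\Delta u=nu,\qquad \pa_t^2 n-\Delta n=\Delta |u|^2,
\end{equation}
on $\DD=\R^3$ or $\TT^3$. It is the scalar form of the model of Langmuir waves introduced in \cite{Zak}. The complex function $u$ is the envelope of the electric field, and the real function $n$ is the fluctuation of the ion density. Smooth solutions conserve the mass $\int|u|^2$ and, on $\R^3$, the energy
\[
 \mathsf E(u,n)=\int |\nabla u|^2+n|u|^2+\tfrac12 n^2+\tfrac12\big||\nabla|^{-1}\pa_t n\big|^2 .
\]

Zakharov \cite{Zak} predicted that Langmuir waves in three dimensions collapse in finite time. Asymptotic and numerical studies of \eqref{eq:Z} support a self-similar collapse at the scale $(T-t)^{2/3}$; see \cite{BZS,ZS,LPSSW} and the book \cite{SS}. Proving that a finite-time singularity occurs on $\R^3$ has been a long-standing open problem. The system is locally well posed in the energy space by Bourgain--Colliander \cite{BC} and Ginibre--Tsutsumi--Velo \cite{GTV}. Merle \cite{Mer96} showed that radial solutions with negative energy blow up in finite \emph{or infinite} time. Guo--Nakanishi--Wang \cite{GNW} obtained a dichotomy between this alternative and scattering for radial data below the ground state. Lower bounds on the rate of a hypothetical blowup were proved in \cite{Mas1,CCS}. The work closest to ours is that of Masselin \cite{Mas2}, who constructed solutions of the limiting profile equations \eqref{eq:prof} below. These profiles do not give exact solutions of \eqref{eq:Z}.

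Finite-time blowup is known in two other dimensions. Glangetas--Merle \cite{GM} found exact self-similar solutions on $\R^2$, and Kishimoto--Maeda \cite{KM} transferred them to $\TT^2$. On $\R^4$, Krieger--Schmid \cite{KS} constructed blowup by concentrating the Aubin--Talenti ground state. In these dimensions the cubic Schr\"odinger equation is mass-critical and energy-critical, respectively, and the constructions rely on this. Solutions on $\TT^2$ also give solutions on $\TT^3$ that are singular along a circle, but they give no finite-energy solution on $\R^3$.

\subsection{Motivation}

These results leave the following question.

\begin{ques}\label{q}
Does \eqref{eq:Z} have a smooth finite-energy solution on $\R^3$ that blows up in finite time? Does the predicted self-similar collapse occur?
\end{ques}

Dropping $\pa_t^2n$ in \eqref{eq:Z} gives the focusing cubic Schr\"odinger equation, for which blowup is classical \cite{SS}; see \cite{Yang} for recent progress. The predicted collapse lies in the opposite regime, where $\pa_t^2n$ dominates $\Delta n$. There are two obstacles in this regime. First, the two neglected terms, $\Delta n$ and the time derivative of the envelope, are singular perturbations. Second, the phase of $u$ rotates infinitely fast in self-similar time. A direct estimate for the error therefore loses a factor $\exp(C(T-t)^{-1/3})$.

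Our normalization of the profile is modeled on the work of Chen \cite{Ch1,Ch2} on 3D Euler with $C^{1,1/3-}$ velocity. In \cite{Ch1}, a limiting profile with infinite rates is made accessible by a normalization at the origin. The profile equation and its linearization then become fixed-point problems for integrals that start at the origin. In \cite{Ch2}, the singularity of the reduced model is lifted to the full equation, with the large rate as a large parameter. Our argument for \eqref{eq:Z} has a similar outline and answers both parts of Question~\ref{q} affirmatively. No theorem of \cite{Ch1,Ch2} is used in the proofs.

\subsection{Self-similar profile equation}

The system is invariant under $(u,n)(t)\mapsto(\bar u,n)(T-t)$. Except in Section~\ref{sec:main}, we place the singularity at $t=0$ and work with $t>0$. Set
\[
 \lam=t^{2/3},\qquad y=x/\lam,\qquad r=|y|,\qquad \Lambda=y\cdot\nabla_y,\qquad D=\lam\pa_\lam-\Lambda .
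\]
For real functions $A,B,W$ of $(\lam,y)$ and a real function $\varpi$ of $\lam$, we make the ansatz
\begin{equation}\label{eq:ansatz}
 u=\lam^{-3/2}e^{i\theta(t)}\big(A+i\lam^{1/2}B\big),\qquad n=\lam^{-2}W,\qquad \theta'=\lam^{-2}\varpi .
\end{equation}
Since $\pa_t(\lam^df)=\frac23\lam^{d-3/2}(D+d)f$, the system \eqref{eq:Z} becomes $E_1=E_2=E_3=0$, where
\begin{equation}\label{eq:E}
\begin{aligned}
 E_1&=(\Delta-\varpi-W)A-\tfrac23\lam(D-1)B,\\
 E_2&=\tfrac49(D-2)(D-\tfrac72)W-\lam\Delta W-\Delta(A^2+\lam B^2),\\
 E_3&=(\Delta-\varpi-W)B+\tfrac23(D-\tfrac32)A .
\end{aligned}
\end{equation}
The phase rate in self-similar time is $t\theta'=\lam^{-1/2}\varpi$, which is infinite at $\lam=0$. In that limit, the first two equations reduce to the following system for $(\varpi,A,W)=(\om,P,N)$:
\begin{equation}\label{eq:prof}
 \Delta P=(\om+N)P,\qquad \tfrac49(\Lambda+2)(\Lambda+\tfrac72)N=\Delta(P^2).
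\end{equation}

\begin{definition}[\bf Admissible profile]
A solution $(\om,P,N)$ of \eqref{eq:prof} is an \emph{admissible profile} if the following hold. The number $\om$ is positive. The functions $P,N$ are radial, smooth on $\R^3$, and analytic near $0$. The function $P$ is Schwartz, with $P>0$ and $\pa_rP\le0$. All derivatives of $N$ are bounded, and $N\to0$ at infinity. We call $\int P^2$ the mass of the profile.
\end{definition}

\subsection{Main results: finite-time collapse}\label{sec:main}

The existence of profiles goes back to Masselin \cite{Mas2}. We include a short proof that gives the properties needed here.

\begin{thm}[\bf Limiting profiles]\label{thm:profile}
For every $M>0$ there is an admissible profile of mass $M$.
\end{thm}

Our main result is that \emph{every} admissible profile lifts to the full system.

\begin{thm}[\bf Asymptotically self-similar blowup]\label{thm:main}
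Let $\DD=\R^3$ or $\TT^3$, and let $x_1,\dots,x_K\in\DD$ be distinct, with $K\ge1$. Let $(\om_k,P_k,N_k)$ be admissible profiles with masses $M_k$. Let $u_*,n_*\in C_c^\infty(\DD\setminus\{x_1,\dots,x_K\})$, with $n_*$ real, and let $r_0>0$ be sufficiently small. Then there are $T>0$ and a solution
\[
 (u,n)\in C^\infty\big([0,T);H^\infty(\DD)\big)
\]
of \eqref{eq:Z}, with finite energy if $\DD=\R^3$, that has the following properties. Put $\lam=(T-t)^{2/3}$ and $y_k=\operatorname{dist}(x,x_k)/\lam$. There are phases $\vartheta_k(t)$ such that
\[
 u=\sum_{k=1}^K\lam^{-3/2}e^{i\vartheta_k}P_k(y_k)+u_*+\tilde u,\qquad n=\sum_{k=1}^K\lam^{-2}N_k(y_k)+\tilde n,
\]
and, as $t\to T$,
\begin{equation}\label{eq:conv}
 \|\tilde u\|_{L^2}+\lam\|\nabla\tilde u\|_{L^2}+\lam^{3/2}\|\tilde u\|_{L^\infty}+\lam^2\|\tilde n\|_{L^\infty}\to0,\qquad \lam^2\vartheta_k'\to\om_k .
\end{equation}
Moreover, $(u,n)\to(u_*,n_*)$ uniformly outside the balls $B(x_k,2r_0)$. In particular, as $t\to T$,
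\[
 \|\nabla u\|_{L^2}\asymp(T-t)^{-2/3},\qquad \|u\|_{L^\infty}\asymp(T-t)^{-1},\qquad \|n\|_{L^\infty}\asymp(T-t)^{-4/3},
\]
and $|u(t)|^2\rightharpoonup|u_*|^2+\sum_kM_k\delta_{x_k}$ as measures.
\end{thm}

\begin{cor}[\bf Arbitrary mass, arbitrary energy]\label{cor}
For every $M>0$, there is a smooth radial finite-energy solution on $\R^3$ of mass $M$ that blows up at a finite time $T$, with $|u(t)|^2\rightharpoonup M\delta_0$ as $t\to T$. For every $e\in\R$, there is a smooth radial solution on $\R^3$ with energy $e$ that blows up in finite time.
\end{cor}

To our knowledge, these are the first finite-energy solutions of \eqref{eq:Z} on $\R^3$ that are proved to blow up in finite time.

\begin{remark}[\bf No mass threshold]
In two dimensions, blowup requires at least the mass of the ground state \cite{SS}. By Theorems~\ref{thm:profile} and \ref{thm:main}, in three dimensions the masses $M_k>0$ are arbitrary.
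\end{remark}

\begin{remark}[\bf Scope]
Corollary~\ref{cor} shows that the finite-time alternative in \cite{Mer96} occurs. We do not prove that it occurs for all data with negative energy, or that the collapse is stable. We also do not treat the vector Zakharov system.
\end{remark}

\subsubsection{Related constructions}

Besides a normalization like that of \cite{Ch1}, we use several known ideas. Solving away from the singular time and passing to a limit is due to Merle \cite{Mer90}. High-order approximate solutions are used to absorb polynomial losses in \cite{KST,RS}, and in \cite{KS} for the 4D Zakharov system. Expansions with logarithms are standard in Fuchsian analysis \cite{Kic}. The modulated energy is of the type introduced by Weinstein \cite{Wei}. We avoid the loss of derivatives in \eqref{eq:Z} by differentiating in time, as Ozawa--Tsutsumi \cite{OT} do. Profiles of a different limiting model, the compressible Euler equations, have been lifted to defocusing dispersive equations in \cite{MRRS,SWZ}.

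\subsection{Ideas of the proof}

\subsubsection{\bf Construct the limiting profile}

Let $\beta=9P(0)^2$. With the usual choice $\om=1$, one has $N(0)=\beta/(14-\beta)$, which diverges at $\beta=14$. As in \cite{Ch1}, we instead prescribe the sum of the rate and the nonlocal term at the origin: $\om+N(0)=-6$. The problem is then regular at $\beta=14$, where $\om=0$. This endpoint solution does not describe a collapse, but it anchors a shooting argument on the interval $14\le\beta<44$.

\subsubsection{\bf Construct the correctors}

We solve \eqref{eq:E} to all orders in $\lam$. At order $\lam^z$ we must invert a linear operator $\cL(z)$, whose spectrum we do not know. Integrating from the origin gives a contraction when $z$ is very negative. This single estimate implies that $\cL(z)$ has a meromorphic right inverse. A pole at an integer costs only powers of $\log\lam$.

\subsubsection{\bf Lift the singularity}

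The approximate solution has error $O(t^J)$ for every $J$. It is therefore enough to bound the growth rate of perturbations by $C/t$, whereas the potential has size $t^{-4/3}$. The large terms cancel in a modulated energy. Since $P>0$, the Schr\"odinger part of this energy is coercive up to one mode, which we control by a phase shift. To control the coupling, we write the density perturbation as $\operatorname{div}\xi$ and add $t^{-2}\|\xi\|_{L^2}^2$ to the energy. The weight $t^{-2}$ matches the size of $\|u\|_{L^\infty}^2$.

\subsection{Organization and notations}

Section~\ref{sec:profile} proves Theorem~\ref{thm:profile}. Section~\ref{sec:lin} solves the linearized profile equations, and Section~\ref{sec:app} builds the approximate solution. Section~\ref{sec:lift} proves Theorem~\ref{thm:main} and Corollary~\ref{cor}. Appendix~\ref{app} contains two standard lemmas.

We write $\ip fg=\int f\bar g$ and $\|f\|=\|f\|_{L^2}$. A quantity is $O(t^\infty)$ if it is bounded by $C_Jt^J$ for every $J$. We use the following spaces of radial functions on $\R^3$ that are smooth, and analytic near $0$:
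\[
 \cS=\{f:\ f\text{ is Schwartz}\},\qquad \cP=\{f:\ \text{each derivative of $f$ has at most polynomial growth}\}.
\]
Both are preserved by $\Delta$ and $\Lambda$, and $\cP\cdot\cS\subset\cS$.

\section{Construction of the limiting profile}\label{sec:profile}

In this section, we prove Theorem~\ref{thm:profile}. We first solve a fixed-point problem near the origin, and then select $P(0)$ by shooting.

\subsection{Normalization and the fixed point map}

Define
\begin{equation}\label{eq:T}
 \cT f(r)=\frac14f(r)-\frac18\int_0^1s^{1/2}f(sr)\,ds,\qquad\text{so that}\quad \cT r^{2k}=\frac{2k+1}{2(4k+3)}\,r^{2k}.
\end{equation}
Write $P=\frac13\sqrt\beta\,Q$ and consider
\begin{equation}\label{eq:Q}
 \Delta Q=(\om+N)Q,\qquad N=\beta r^{-2}\cT(Q^2-1),\qquad Q(0)=1 .
\end{equation}
For $k\ge1$, formula \eqref{eq:T} gives $\frac49(\Lambda+2)(\Lambda+\frac72)(9r^{-2}\cT r^{2k})=\Delta r^{2k}$. Hence every even real-analytic solution of \eqref{eq:Q} gives a solution of \eqref{eq:prof}.

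We impose $\om+N(0)=-6$, that is, $Q=1-r^2+O(r^4)$. Then $N(0)=-\frac37\beta$, so we take
\[
 \om=\tfrac37(\beta-14),\qquad \beta\in[14,44).
\]

\begin{lem}\label{lem:local}
For each $\beta\in[14,44)$, \eqref{eq:Q} has an even analytic solution $Q=1-r^2+O(r^4)$ near $0$, depending continuously on $\beta$. If $\beta$ is close to $44$, there is $\rho>0$ such that $Q>0$ on $[0,\rho]$ and $Q(\rho)>1$.
\end{lem}

\begin{proof}
For $\phi=Q-1$, the equation reads $\cA\phi=\om r^2+\cN(\phi)$, where
\[
 \cA=r^2\Delta-2\beta\cT,\qquad \cN(\phi)=\om r^2\phi+\beta\cT(\phi^2)+\beta\phi\,\cT(2\phi+\phi^2).
\]
We have $\cA r^{2k}=d_kr^{2k}$ with $d_k=(2k+1)(2k-\frac{\beta}{4k+3})$. Thus $d_1=-\om$, $d_2=\frac5{11}(44-\beta)$, and $d_k\ge1$ for $k\ge3$. Write $\phi=-r^2+br^4+\psi$ with $\psi=O(r^6)$. The equation holds at order $r^2$. At order $r^4$ it gives
\[
 b=\big(6+\tfrac5{22}\beta\big)/d_2>0,
\]
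so that $b\to+\infty$ as $\beta\uparrow44$. The remaining equation is
\begin{equation}\label{eq:fix}
 \psi=\cA^{-1}\Pi_6\,\cN(-r^2+br^4+\psi),
\end{equation}
where $\Pi_6$ keeps the terms of degree at least six.

We use the Banach algebra norm $\|\sum f_kr^{2k}\|_\rho=\sum|f_k|\rho^{2k}$. Both $\cT$ and $\cA^{-1}\Pi_6$ have norm at most one. Let $\eta=\rho^2+b\rho^4\le1$. On the ball $\|\psi\|_\rho\le\eta$, the right side of \eqref{eq:fix} has norm at most $C\eta^2$ and Lipschitz constant at most $C\eta$, with $C$ independent of $\beta$. If $\eta$ is small, there is a fixed point with $\|\psi\|_\rho\le C\eta^2$. It is continuous in $\beta$, since $\rho$ can be chosen locally constant in $\beta$.

For $\beta$ close to $44$, take $\rho^2=2/b$. Then $\eta=3\rho^2$ is small. On $[0,\rho]$ we have $|\phi|\le2\eta<1$, and $\phi(\rho)=\rho^2+O(\rho^4)>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:profile}}

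Let $\delta=1-Q^2$ and $H(r)=\int_0^1s^{1/2}\delta(sr)\,ds$. For $r>0$, equation \eqref{eq:Q} is the analytic ODE system
\begin{equation}\label{eq:ode}
 Q''+\tfrac2rQ'=(\om+N)Q,\qquad rH'=\delta-\tfrac32H,\qquad r^2N=-\tfrac\beta4\delta+\tfrac\beta8H .
\end{equation}
Let $(0,r_\beta)$ be the maximal interval on which $Q>0$ and $Q'<0$. There $\delta\in(0,1)$ is increasing. Hence
\begin{equation}\label{eq:sign}
 H'>0,\qquad 0\le H\le\tfrac23\delta,\qquad -\tfrac\beta4\le r^2N\le-\tfrac\beta6\delta .
\end{equation}
If $r_\beta<\infty$, the solution extends past $r_\beta$, and \eqref{eq:sign} also holds at $r_\beta$. We then say that $\beta$ is of type I if $Q(r_\beta)=0$, and of type II if $Q(r_\beta)>0$ and $Q'(r_\beta)=0$.

\step{Both types are open}
For type I, $Q'(r_\beta)\ne0$ by uniqueness for the linear equation satisfied by $Q$. For type II, we have $Q''(r_\beta)\ge0$. Suppose that $Q''(r_\beta)=0$. Then $\om+N=0$ and $\delta'=0$ at $r_\beta$. By \eqref{eq:ode}, at this point
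\[
 r^2Q'''=\big(r^2(\om+N)\big)'Q=\big(2\om r+\tfrac\beta8H'\big)Q>0 .
\]
This forces $Q'>0$ just to the left of $r_\beta$, a contradiction. The exit is therefore transversal in both cases. By continuous dependence, the two types form disjoint open subsets of $[14,44)$.

\step{Both types occur}
By Lemma~\ref{lem:local}, every $\beta$ close to $44$ is of type II. Now let $\beta=14$, so that $\om=0$. By \eqref{eq:sign}, $(r^2Q')'<0$ on $(0,r_\beta)$, which excludes type II. Suppose that $r_\beta=\infty$. Then $g=rQ$ is positive and satisfies $g''=Ng\le-\frac73\delta r^{-2}g$. If $Q(\infty)>0$, then $g''\le-c/r$ for large $r$, and $g$ becomes negative. If $Q(\infty)=0$, then $g''\le-2r^{-2}g$ for large $r$. Since $2>\frac14$, Sturm comparison with the Euler equation shows that $g$ has a zero. Both cases are impossible, so $\beta=14$ is of type I.

\step{The profile}
Since $[14,44)$ is connected, some $\beta\in(14,44)$ has $r_\beta=\infty$. For this value, $\om>0$, and $N=O(r^{-2})$ by \eqref{eq:sign}. The function $g=rQ$ satisfies $0<g\le r$, and $g''\ge\frac\om2g$ for large $r$. Hence $g$ decays exponentially, and so do $g''$ and $g'$. Differentiating \eqref{eq:ode}, we find inductively that all derivatives of $N$ are bounded and all derivatives of $Q$ decay exponentially. Thus $(\om,P,N)$ is admissible.

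Finally, $(\ell^2\om,P(\ell\,\cdot),\ell^2N(\ell\,\cdot))$ is admissible for every $\ell>0$, and its mass is $\ell^{-3}\int P^2$. This proves Theorem~\ref{thm:profile}. \qed

\section{The linearized profile equations}\label{sec:lin}

In this section, we fix an admissible profile and solve the equations for the correctors. Let
\[
 L=-\Delta+\om+N,\qquad \cR=L^{-1}\Pi,
\]
where $\Pi$ is the orthogonal projection onto $P^\perp$ and $L^{-1}$ is the inverse on $P^\perp$. By Lemma~\ref{lem:L}, $\cR$ is bounded from $L^2$ to $H^2$, is continuous on the Schwartz space, and preserves $\cS$. For $z\in\CC$ and $(\al,m,\kappa)\in\cS\times\cP\times\CC$, define
\begin{equation}\label{eq:Lz}
 \cL(z)(\al,m,\kappa)=\Big(-L\al-(\kappa+m)P,\ \ \tfrac49(\Lambda+2-z)(\Lambda+\tfrac72-z)m-2\Delta(P\al),\ \ 2\ip\al P\Big).
\end{equation}
The first two components linearize $E_1,E_2$ in the direction $\lam^z(\al,m,\kappa)$ of $(A,W,\varpi)$. The third linearizes the mass. The main result of this section is the following.

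\begin{prop}\label{prop:solve}
Let $j\ge1$ be an integer, and let $\mathbf f$ be a polynomial with real coefficients in $\cS\times\cP\times\R$. There is a polynomial $\mathbf x$ with real coefficients in the same space such that
\[
 \cL(\lam\pa_\lam)\big(\lam^j\mathbf x(\log\lam)\big)=\lam^j\mathbf f(\log\lam).
\]
\end{prop}

\subsection{A contraction estimate}

\begin{lem}\label{lem:contr}
If $z$ is real and sufficiently negative, then $\cL(z)$ is injective on $\cS\times\cP\times\CC$.
\end{lem}

\begin{proof}
For $c>\frac32$, the unique smooth solution of $(\Lambda+c)m=g$ is obtained by integrating from the origin:
\[
 m=\cI_cg=\int_0^1s^{c-1}g(s\,\cdot)\,ds,\qquad \|\cI_cg\|\le(c-\tfrac32)^{-1}\|g\| .
\]
Suppose that $\cL(z)(\al,m,\kappa)=0$. The first and third components give $\al=-\cR(Pm)$. The second gives $m=\frac92\cI_{2-z}\cI_{7/2-z}\Delta(P\al)$, which belongs to $L^2$. Thus $m=\cK_zm$, where
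\[
 \cK_zm=-\tfrac92\cI_{2-z}\cI_{7/2-z}\Delta\big(P\,\cR(Pm)\big),\qquad \|\cK_z\|_{L^2\to L^2}\les|z|^{-2}.
\]
For large $|z|$ we get $m=0$. Then $\al=0$ and $\kappa=0$.
\end{proof}

\subsection{Solutions that are regular at the origin}

Fix $f\in\cS$ and $g\in\cP$. We set the first two components of \eqref{eq:Lz} equal to $f$ and $g$, and use the first equation to eliminate $\Delta\al$ from the second. This gives the equivalent ODE system
\begin{equation}\label{eq:linode}
\begin{gathered}
 \Delta\al=(\om+N)\al+\Phi,\qquad \Phi=f+(\kappa+m)P,\\
 \big[\tfrac49(\Lambda+2-z)(\Lambda+\tfrac72-z)-2P^2\big]m=g+2P(f+\kappa P)+4(\om+N)P\al+4P'\al' .
\end{gathered}
\end{equation}
For integers $k\ge0$, let
\[
 q_k(z)=\tfrac49(2k+2-z)(2k+\tfrac72-z)-2P(0)^2 .
\]
The zeros of these polynomials form a closed discrete set $\Sigma\subset\R$, which is bounded below.

\begin{lem}\label{lem:frob}
For $z\notin\Sigma$ and $\al_0,\kappa\in\CC$, \eqref{eq:linode} has a unique smooth radial solution $(\al,m)$ that is analytic near $0$ and has $\al(0)=\al_0$. It is affine in $(\al_0,\kappa)$, and $m\in\cP$.

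For each $R>0$, there is a nonzero polynomial $q(z)$ such that $q(z)(\al,m)$ is holomorphic in $|z|<R$. The convergence of its power series at $r=0$, and the polynomial bounds on the derivatives of $q(z)m$, are uniform for $|z|<R$.
\end{lem}

\begin{proof}
\step{Near the origin}
For $\mathbf a=(\al,\Lambda\al,m,\Lambda m)$, the system \eqref{eq:linode} has the form
\[
 \Lambda\mathbf a=\mathbf M(z,r^2)\mathbf a+\mathbf b(r^2).
\]
The coefficients are analytic in a fixed disc about $r=0$, and $\mathbf M$ is polynomial in $z$. Here we have written $P'\al'=(P'/r)\Lambda\al$. The matrix $\mathbf M(z,0)$ is block triangular, and
\[
 \det\big(2k-\mathbf M(z,0)\big)=\tfrac94\cdot 2k(2k+1)\,q_k(z).
\]
Insert $\mathbf a=\sum_k\mathbf a_kr^{2k}$. At order zero, $\mathbf a_0=(\al_0,0,m_0,0)$, and $m_0$ is found by dividing by $q_0(z)$. For $k\ge1$, $\mathbf a_k$ is found by inverting $2k-\mathbf M(z,0)$. For $|z|\le R$ and $k>k_0(R)$, this inverse is $O(1/k)$. The majorant argument of the Frobenius method therefore gives uniform convergence after multiplication by $q=\prod_{k\le k_0}q_k$. The system is linear and regular for $r>0$. Hence the solution extends to all $r$, holomorphically in $z$.

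\step{Far field}
The function $p=P'/P\le0$ solves $p'=-p^2-2p/r+\om+N$ for all $r>0$. It is bounded on $[1,\infty)$, since otherwise it would reach $-\infty$ at a finite $r$. By the equation, its derivatives are bounded there too. Set $\mu=P\al$ and $\eta=P\al'-P'\al$. Then
\[
 \mu'=\eta+2p\mu,\qquad (r\eta)'=-\eta+rP\Phi,\qquad P'\al'=p(\eta+p\mu).
\]
Let $S=|\mu|+r|\eta|+|m|+|\Lambda m|$. We use these identities, $p\le0$, the decay of $P$, and the second line of \eqref{eq:linode}. They give $S'\le C(r^{-1}S+r^C)$ for almost every $r\ge1$. Thus $S$ has polynomial growth. Differentiating the system for $(\mu,\eta,m,\Lambda m)$ gives the same for all derivatives. Applied to $q(z)(\al,m)$, this argument is uniform for $|z|\le R$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:solve}}

By linearity, we may assume that $\mathbf f(s)=s^\ell(f,g,c)$. Let $(\al,m)$ be given by Lemma~\ref{lem:frob}. Then $\Phi\in\cS$, and $\Phi$ is a meromorphic function of $z\in\CC$ with values in the Schwartz space. The function $\al$ may grow. We choose $(\al_0,\kappa)$ to remove this growth and to satisfy the third equation.

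Let $\al^\flat=-\cR\Phi+c'P$, with $c'$ chosen so that $\al^\flat(0)=\al_0$. We impose
\begin{equation}\label{eq:two}
 \ip\Phi P=0,\qquad 2\ip{\al^\flat}P=c .
\end{equation}
If \eqref{eq:two} holds, then $\al-\al^\flat$ is smooth and radial, vanishes at $0$, and solves $L(\al-\al^\flat)=0$. Hence $\al=\al^\flat\in\cS$ and $\cL(z)(\al,m,\kappa)=(f,g,c)$.

The conditions \eqref{eq:two} form a $2\times2$ linear system for $(\al_0,\kappa)$, with coefficients meromorphic in $z\in\CC$. For $z\notin\Sigma$, a nonzero null vector of its matrix gives a nonzero element of the kernel of $\cL(z)$. By Lemma~\ref{lem:contr}, the determinant does not vanish identically. Cramer's rule now gives a meromorphic family $\mathbf y(z)=(\al,m,\kappa)$ with
\[
 \cL(z)\mathbf y(z)=(f,g,c).
\]
The order of its pole at $z=j$, if there is one, is bounded independently of $r$.

Let $\Gamma$ be a small circle about $j$ that neither meets nor encloses any other pole or point of $\Sigma$. On $\Gamma$, the bounds and the disc of analyticity defining $\cS\times\cP\times\CC$ are uniform. Therefore the Laurent coefficients of $\mathbf y$ at $j$ belong to this space. By the residue theorem,
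\[
 \frac{\ell!}{2\pi i}\oint_\Gamma\frac{\lam^z\,\mathbf y(z)}{(z-j)^{\ell+1}}\,dz=\lam^j\mathbf x(\log\lam)
\]
for a polynomial $\mathbf x$ with coefficients in $\cS\times\cP\times\CC$. Applying $\cL(\lam\pa_\lam)$ under the integral gives $\lam^j(\log\lam)^\ell(f,g,c)$. Taking real parts completes the proof. \qed

\section{Construction of the approximate solution}\label{sec:app}

In this section, we construct a solution of \eqref{eq:Z} up to an error that vanishes to infinite order at $t=0$.

\begin{prop}\label{prop:app}
Let $(\om,P,N)$ be admissible and $0<r_0\le\frac14$. There are smooth radial functions $(u_a,n_a)$ on $(0,r_0]\times\R^3$, supported in $|x|\le2r_0$, with the following properties as $t\to0$.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item \textsl{Equations.} We have $\pa_t^2n_a-\Delta n_a=\Delta|u_a|^2$. The error $F=i\pa_tu_a+\Delta u_a-n_au_a$ and all its derivatives are $O(t^\infty)$, uniformly in $x$. Each derivative of $u_a$ and $n_a$ is bounded by a power of $t^{-1}$.
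\item \textsl{Field.} We have $u_a=\lam^{-3/2}e^{i\theta(t)}U(t,x/\lam)$, where $U\to P$ and $t\pa_tU$ is bounded in the Schwartz space. Moreover, $\lam^2\theta'\to\om$ and $|\theta''|\les\lam^{-2}t^{-1}$.
\item \textsl{Density.} We have $\|\lam^2n_a-N(\cdot/\lam)\|_{L^\infty}\to0$ and $|\pa_tn_a|\les(\lam+|x|)^{-7/2}\le\lam^{-2}t^{-1}$.
\end{enumerate}
\end{prop}

\subsection{The formal expansion}

We consider formal series $\sum_{j\ge0}\lam^jf_j(\log\lam)$, where each $f_j$ is a polynomial. We write $f\equiv0\pmod{\lam^J}$ if $f_j=0$ for $j<J$. The operator $D$ preserves the index $j$.

\begin{lem}\label{lem:formal}
There are real formal series $A,B$ with coefficients in $\cS$, $W$ with coefficients in $\cP$, and $\varpi$ with coefficients in $\R$, such that $(A_0,W_0,\varpi_0)=(P,N,\om)$ and $E_1=E_2=E_3=0$.
\end{lem}

\begin{proof}
We also track the mass defect $E_0=\int(A^2+\lam B^2)\,dy-\int P^2dy$. The operator $\Lambda+\frac32$ is skew-adjoint, so \eqref{eq:E} gives
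\begin{equation}\label{eq:mass}
 \int(AE_3-BE_1)\,dy=\frac23\int\Big(A(D-\tfrac32)A+\lam B(D-1)B\Big)dy=\frac13\lam\pa_\lam E_0 .
\end{equation}
We prove by induction on $j$ that there are finite sums with
\begin{equation}\label{eq:ind}
 E_0,E_1,E_2\equiv0\pmod{\lam^{j+1}},\qquad E_3\equiv0\pmod{\lam^j}.
\end{equation}
For $j=0$, take $(A,B,W,\varpi)=(P,0,N,\om)$.

Assume \eqref{eq:ind}, and let $\lam^je(\log\lam)$ be the term of index $j$ in $E_3$. By \eqref{eq:mass}, the coefficients of $e$ are orthogonal to $P$. Adding $\lam^j\cR e(\log\lam)$ to $B$ removes this term. It changes $E_0,E_1,E_2$ only at indices at least $j+1$.

Next, add $\lam^{j+1}\mathbf x(\log\lam)$ to $(A,W,\varpi)$. This changes $E_3$ only at indices at least $j+1$. Modulo $\lam^{j+2}$, it changes $(E_1,E_2,E_0)$ by $\cL(\lam\pa_\lam)(\lam^{j+1}\mathbf x(\log\lam))$. By Proposition~\ref{prop:solve}, we can choose $\mathbf x$ to remove the terms of index $j+1$ in $(E_1,E_2,E_0)$. This gives \eqref{eq:ind} for $j+1$.
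\end{proof}

\subsection{Far-field structure of the density}

The coefficients $W_j$ may grow in $y$, so we estimate them in the original variables. Write $A^2+\lam B^2=\sum_j\lam^jG_j(\log\lam,y)$, and define
\[
 \nu_j(t,x)=\lam^{j-2}W_j(\log\lam,x/\lam),\qquad g_j(t,x)=\lam^{j-3}G_j(\log\lam,x/\lam),\qquad \varrho=(t^4+|x|^6)^{1/6}.
\]
Note that $\varrho\asymp\lam+|x|$. With $\nu_{-1}=0$, the equation $E_2=0$ reads
\begin{equation}\label{eq:nu}
 \pa_t^2\nu_j=\Delta\nu_{j-1}+\Delta g_j .
\end{equation}

\begin{lem}\label{lem:far}
Each $\nu_j$ extends smoothly to $([0,\infty)\times\R^3)\setminus\{(0,0)\}$. There are integers $\ell_j$, with $\ell_0=0$, such that
\begin{equation}\label{eq:nuest}
 |\pa_t^a\pa_x^b\nu_j|\les_{j,a,b}\varrho^{\,j-2-\frac32a-|b|}\,(1+|\log\varrho|)^{\ell_j}.
\end{equation}
\end{lem}

\begin{proof}
Since $G_j$ has Schwartz coefficients, $g_j$ extends smoothly by zero to $\{t=0,\ x\ne0\}$. Integrating \eqref{eq:nu} twice from $t=1$ gives the extension of $\nu_j$, by induction on $j$.

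The vector field $\mathsf S=\frac32t\pa_t+x\cdot\nabla_x$ equals $\lam\pa_\lam$ at fixed $y$. Let $\ell_j$ be the degree of $W_j$ in $\log\lam$. Then, for $s>0$,
\[
 \nu_j(s^{3/2}t,sx)=s^{j-2}\sum_{i=0}^{\ell_j}\frac{(\log s)^i}{i!}\big((\mathsf S-j+2)^i\nu_j\big)(t,x).
\]
Differentiate this identity in $(t,x)$ and evaluate on the compact set $\{\varrho=1,\ t\ge0\}$. This gives \eqref{eq:nuest}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:app}}

Let $\chi$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. We sum the series by Borel's method. For a sequence $r_0\ge\delta_j\downarrow0$, set
\[
 n^\sharp=\sum_j\chi(\varrho/\delta_j)\nu_j,\qquad A^\sharp=\chi(\lam|y|/r_0)\sum_j\chi(\lam/\delta_j)\lam^jA_j .
\]
Define $B^\sharp$ like $A^\sharp$, and define $\varpi^\sharp$ in the same way without the spatial cutoff.

For $j\ge1$, we take $\delta_j$ so small that two conditions hold. First, for $a+|b|\le j$, the derivative $\pa_t^a\pa_x^b$ of the $j$-th term of $n^\sharp$ is at most $2^{-j}\varrho^{j-\frac52-\frac32a-|b|}$. This is possible by \eqref{eq:nuest}. Second, the $j$-th terms of the other sums, and their first $j$ derivatives under $\lam\pa_\lam$, are at most $2^{-j}\lam^{j-1/2}$ in the first $j$ Schwartz seminorms (in absolute value for $\varpi^\sharp$). Then, for all $J,a,b$ and $\varrho\le1$,
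\begin{equation}\label{eq:borel1}
 \Big|\pa_t^a\pa_x^b\Big(n^\sharp-\sum_{j\le J}\nu_j\Big)\Big|\les\varrho^{J-\frac32-\frac32a-|b|}.
\end{equation}
Likewise, in every Schwartz seminorm,
\begin{equation}\label{eq:borel2}
 (\lam\pa_\lam)^a\Big(A^\sharp-\sum_{j\le J}\lam^jA_j\Big)=O(\lam^{J+1/2}),
\end{equation}
and the same holds for $B^\sharp$ and $\varpi^\sharp$. Define $u_a$ and $\theta$ by \eqref{eq:ansatz}, using $(A^\sharp,B^\sharp,\varpi^\sharp)$. Property (ii) follows from \eqref{eq:borel2} with $J=0$.

\step{The wave equation}
Let $G^\sharp=(\pa_t^2-\Delta)n^\sharp-\Delta|u_a|^2$. It is supported in $|x|\le r_0$, and it is smooth up to $t=0$ for $x\ne0$. By \eqref{eq:nu},
\[
 (\pa_t^2-\Delta)\sum_{j\le J}\nu_j-\Delta\sum_{j\le J}g_j=-\Delta\nu_J .
\]
We combine this with \eqref{eq:nuest}--\eqref{eq:borel2} and $\lam\le\varrho$, and take $J$ arbitrarily large. It follows that every derivative of $G^\sharp$ vanishes faster than any power of $\varrho$. Thus $G^\sharp$ is smooth on $[0,r_0]\times\R^3$, and its Taylor series at $(0,0)$ is zero.

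Let $n^c$ solve $(\pa_t^2-\Delta)n^c=-G^\sharp$ with zero data at $t=0$. It is smooth up to $t=0$ and supported in $|x|\le r_0+t$. The recursion $\pa_t^{a+2}n^c=\Delta\pa_t^an^c-\pa_t^aG^\sharp$ shows that its Taylor series at $(0,0)$ is also zero. Hence $n_a=n^\sharp+n^c$ solves the wave equation in (i), and \eqref{eq:borel1} holds with $n_a$ in place of $n^\sharp$. Property (iii) and the polynomial bounds in (i) follow from the case $J=0$, \eqref{eq:nuest} and \eqref{eq:borel2}.

\step{The Schr\"odinger equation}
On the support of $u_a$, \eqref{eq:borel1} shows that $\lam^2n_a-\sum_{j\le J}\lam^jW_j$ is bounded by $\lam^{J+1/2}$ times a polynomial in $|y|$. The same holds for its derivatives under $\lam\pa_\lam$ and $\pa_y$. In $E_1$ and $E_3$, this difference multiplies $A^\sharp$ or $B^\sharp$, which are bounded in the Schwartz space. By Lemma~\ref{lem:formal} and \eqref{eq:borel2}, the values of $E_1,E_3$ on $(A^\sharp,B^\sharp,\lam^2n_a,\varpi^\sharp)$ are therefore $O(t^\infty)$, with all derivatives. Since $F=\lam^{-7/2}e^{i\theta}(E_1+i\lam^{1/2}E_3)$, this proves (i). \qed

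\section{Lifting to an exact solution}\label{sec:lift}

In this section, we prove Theorem~\ref{thm:main}. We take $r_0\le\frac14$ so small that the balls $B(x_k,5r_0)$ are embedded, pairwise disjoint, and disjoint from the supports of $u_*$ and $n_*$.

\subsection{Setup}

For $1\le k\le K$, let $(u_k,n_k)$ be the approximate solution of Proposition~\ref{prop:app} for the $k$-th profile, translated to $x_k$. Denote its phase by $\theta_k$ and its error by $F_k$.

We construct a background $(u_0,n_0)$ as follows. The data $(u,n,\pa_tn)=(\bar u_*,n_*,0)$ at $t=0$ determine a formal Taylor series in $t$ that solves \eqref{eq:Z}. Its coefficients are supported in $\operatorname{supp}u_*\cup\operatorname{supp}n_*$. We sum it by Borel's lemma. We then remove the error in the wave equation by solving a linear wave equation with zero data, as above. This changes the density by $O(t^\infty)$. The resulting pair $(u_0,n_0)$ is smooth on $[0,r_0]\times\DD$, has compact support, and vanishes on each $B(x_k,4r_0)$. Its Schr\"odinger error $F_0$ is $O(t^\infty)$ with all derivatives.

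From now on, we write
\[
 u_a=\sum_{k=0}^Ku_k,\qquad n_a=\sum_{k=0}^Kn_k,\qquad F=\sum_{k=0}^KF_k .
\]
The summands have disjoint supports. Therefore Proposition~\ref{prop:app}(i) holds for these sums.

For small $t_1>0$, let $(u,n)$ be the smooth solution of \eqref{eq:Z} given by Lemma~\ref{lem:lwp}, with
\begin{equation}\label{eq:data}
 (u,n,\pa_tn)(t_1)=(u_a,n_a,\pa_tn_a)(t_1).
\end{equation}
We estimate it on an interval $[t_1,t_2]\subset(0,t_0]$, where $t_0$ is small and fixed. \emph{All constants below, including those in $O(t^\infty)$, are independent of $t_1$ and $t_2$.}

\step{The displacement}
Set $m=n-n_a$ and $G=|u|^2-|u_a|^2$. Then $\pa_t^2m=\Delta(m+G)$. Define the vector field $\xi$ by
\[
 \pa_t^2\xi=\nabla(m+G),\qquad \xi(t_1)=\pa_t\xi(t_1)=0 .
\]
By \eqref{eq:data}, we have $m=\operatorname{div}\xi$.

\step{The phase shifts}
Let $\gamma_0=0$. For $1\le k\le K$, define $\gamma_k$ by
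\begin{equation}\label{eq:gamma}
 \gamma_k'=-\|u_k\|^{-2}\int m|u_k|^2,\qquad \gamma_k(t_1)=0 .
\end{equation}
Put
\[
 w_k=e^{i\gamma_k}u_k,\qquad w=\sum_{k=0}^Kw_k,\qquad v=u-w,\qquad \tilde F=\sum_{k=0}^Ke^{i\gamma_k}F_k .
\]
Since $|w|=|u_a|$, we have $G=2\Re(\bar wv)+|v|^2$. The equation for $v$ is
\begin{equation}\label{eq:v}
 i\pa_tv+\Delta v-nv-mw=S,\qquad S=\sum_{k=1}^K\gamma_k'w_k-\tilde F .
\end{equation}
We measure the perturbation by
\[
 X^2=\|v\|_\lam^2+\|m\|^2+\|\pa_t\xi\|^2+t^{-2}\|\xi\|^2,\qquad \|v\|_\lam^2=\|\nabla v\|^2+\lam^{-2}\|v\|^2 .
\]

\subsection{The modulated energy estimate}

\begin{prop}\label{prop:energy}
If $t_0$ is small and $X\le1$ on $[t_1,t_2]$, then $X+\sum_k|\gamma_k|=O(t^\infty)$ on $[t_1,t_2]$.
\end{prop}

\begin{proof}
Let $0\le\chi_k\le1$ be smooth, equal to $1$ on $B(x_k,3r_0)$, and supported in $B(x_k,4r_0)$. Define
\[
 \Omega(t,x)=\sum_{k=1}^K\chi_k\theta_k'+\Big(1-\sum_{k=1}^K\chi_k\Big)\lam^{-2},\qquad D_t=\pa_t-i\Omega .
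\]
Recall that $t=\lam^{3/2}$. By Proposition~\ref{prop:app},
\begin{equation}\label{eq:coef}
 \Omega\asymp\lam^{-2},\qquad |\nabla\Omega|+|n_a|\les\lam^{-2},\qquad |\pa_t\Omega|+|\pa_tn_a|\les\lam^{-2}t^{-1}.
\end{equation}
Integrating by parts in \eqref{eq:gamma}, we get
\begin{equation}\label{eq:gest}
 |\gamma_k'|\les\|\xi\|\,\big\|\nabla|u_k|^2\big\|\les tX\lam^{-5/2}=\lam^{-1}X\le t^{-1}.
\end{equation}
For $k\ge1$, $\Omega=\theta_k'$ on the support of $u_k$, so $D_t$ cancels the derivative of the fast phase. For $k=0$, $D_tw_0$ and its gradient are $O(\lam^{-2})$. Proposition~\ref{prop:app}(ii) and \eqref{eq:gest} therefore give
\begin{equation}\label{eq:west}
\begin{gathered}
 \|w\|_{L^\infty}+\lam\|\nabla w\|_{L^\infty}\les t^{-1},\qquad \|D_tw\|_{L^\infty}+\lam\|\nabla D_tw\|_{L^\infty}\les t^{-2},\\
 \|w_k\|\asymp1,\qquad \|D_tw_k\|\les t^{-1}\qquad(1\le k\le K).
\end{gathered}
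\end{equation}

\step{Estimate of the ground state modes}
For $1\le k\le K$, let $c_k=\ip v{w_k}$, so that $|c_k|\les\lam X$. We use \eqref{eq:v} and
\[
 i\pa_tw_k=(-\Delta+n_a-\gamma_k')w_k+e^{i\gamma_k}F_k .
\]
In $ic_k'$, the terms containing $-\Delta+n_a$ cancel by self-adjointness. The terms $\int m|w_k|^2$ and $\gamma_k'\|w_k\|^2$ cancel by \eqref{eq:gamma}. This leaves
\[
 ic_k'=\ip{mv}{w_k}+\gamma_k'c_k-\ip{\tilde F}{w_k}-\ip v{e^{i\gamma_k}F_k}.
\]
By \eqref{eq:gest} and \eqref{eq:west}, the first two terms are $O(\lam t^{-1}X^2)$ and $O(X^2)$. Since $X\le1\le\lam t^{-1}$, we obtain
\begin{equation}\label{eq:cest}
 |c_k'|\les\lam t^{-1}X+O(t^\infty).
\end{equation}

\step{Coercivity}
For a large constant $C_0$, define
\begin{align*}
 \cH&=\int|\nabla v|^2+(\Omega+n_a)|v|^2+mG+\tfrac12m^2+\tfrac12|\pa_t\xi|^2,\\
 \cE&=\cH+C_0\Big(\lam^{-2}\sum_{k=1}^K|c_k|^2+t^{-2}\|\xi\|^2\Big).
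\end{align*}
We claim that $\cE\asymp X^2$. Let $\mathfrak q(v)=\int|\nabla v|^2+(\Omega+n_a)|v|^2$. Fix a smooth partition $\sum_{k=0}^K\zeta_k^2=1$ such that, for $k\ge1$, $\zeta_k=1$ on $B(x_k,2r_0)$ and $\zeta_k$ is supported in $B(x_k,3r_0)$. Then
\[
 \mathfrak q(v)=\sum_{k=0}^K\mathfrak q(\zeta_kv)+O(\|v\|^2),\qquad \|v\|^2\le\lam^2\|v\|_\lam^2 .
\]
On the support of $\zeta_0$, $n_a$ is bounded. Hence $\mathfrak q(\zeta_0v)\gtrsim\|\zeta_0v\|_\lam^2$.

For $k\ge1$, set $f(y)=\lam^{3/2}(\zeta_kv)(x_k+\lam y)$, regarded as a compactly supported function on $\R^3$, and let $L_k=-\Delta+\om_k+N_k$. By Proposition~\ref{prop:app}(ii) and (iii), as $t\to0$,
\[
 \lam^2\mathfrak q(\zeta_kv)=\ip{L_kf}f+o(1)\|f\|^2,\qquad |\ip f{P_k}|=|c_k|+o(1)\|f\| .
\]
Lemma~\ref{lem:L} now shows that, for small $t_0$,
\[
 \mathfrak q(v)\ge c\|v\|_\lam^2-C\lam^{-2}\sum_k|c_k|^2 .
\]
For the coupling term, we use $m=\operatorname{div}\xi$, \eqref{eq:west}, and $\|v\|_{L^4}^2\les\lam^{1/2}\|v\|_\lam^2$. They give
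\[
 \Big|\int mG\Big|\les\|\xi\|\,\|\nabla(\bar wv)\|+\|m\|\,\|v\|_{L^4}^2\les t^{-1}\|\xi\|\,\|v\|_\lam+\lam^{1/2}X^3 .
\]
By Young's inequality, $\cE\gtrsim X^2$ if $C_0$ is large and $t_0$ is small. The bound $\cE\les X^2$ follows from the same estimates and \eqref{eq:coef}.

\step{The energy identity}
We have $\frac12\frac d{dt}(\|m\|^2+\|\pa_t\xi\|^2)=-\int G\,\pa_tm$. Therefore
\[
 \cH'=2\Re\ip{-\Delta v+nv+mw}{\pa_tv}+\int\pa_tn_a|v|^2+2\Re\ip{m\pa_tw}v+\frac d{dt}\int\Omega|v|^2 .
\]
By \eqref{eq:v}, the first term equals $-2\Re\ip S{\pa_tv}$, and
\[
 \frac d{dt}\int\Omega|v|^2=\int\pa_t\Omega|v|^2+2\int\nabla\Omega\cdot\Im(\bar v\nabla v)+2\Im\ip{\Omega(mw+S)}v .
\]
The last term combines with the time derivatives to form $D_t$. We obtain
\begin{equation}\label{eq:id}
 \cH'=\int\pa_t(\Omega+n_a)|v|^2+2\int\nabla\Omega\cdot\Im(\bar v\nabla v)+2\Re\ip{mD_tw}v-2\Re\ip S{D_tv}.
\end{equation}

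By \eqref{eq:coef}, the first two terms are $O(t^{-1}X^2)$ and $O(\lam^{-1}X^2)$, and $\lam^{-1}\le t^{-1}$. For the third, we integrate by parts and use \eqref{eq:west}:
\[
 |\ip{mD_tw}v|\les\|\xi\|\,t^{-2}\|v\|_\lam\les t^{-1}X^2 .
\]
For the fourth, note that $\ip{D_tv}{w_k}=c_k'-\ip v{D_tw_k}$. By \eqref{eq:gest}--\eqref{eq:cest},
\[
 |\gamma_k'|\,|\ip{w_k}{D_tv}|\les\lam^{-1}X\big(\lam t^{-1}X+O(t^\infty)\big)\les t^{-1}X^2+O(t^\infty).
\]
Finally, \eqref{eq:v} and $\|mv\|_{H^{-1}}\les\|m\|\,\|v\|_{H^1}$ give $\|D_tv\|_{H^{-1}}\les t^{-C}$. Hence $\ip{\tilde F}{D_tv}=O(t^\infty)$.

\step{Summary of the estimates}
By \eqref{eq:cest} and the definition of $X$,
\[
 \frac d{dt}\big(\lam^{-2}|c_k|^2+t^{-2}\|\xi\|^2\big)\le2\lam^{-2}|c_k||c_k'|+2t^{-2}\|\xi\|\,\|\pa_t\xi\|\les t^{-1}X^2+O(t^\infty).
\]
Together with \eqref{eq:id}, this gives $\cE'\le C_1t^{-1}\cE+C_Jt^J$ for every $J$, with $C_1$ independent of $J$. Since $\cE(t_1)=0$, for $J>C_1$ we get
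\[
 \cE(t)\le C_J\int_{t_1}^t(t/s)^{C_1}s^J\,ds\le C_Jt^{J+1}.
\]
Thus $X=O(t^\infty)$. Integrating \eqref{eq:gest} gives the bound for $\gamma_k$.
\end{proof}

\subsection{Higher order estimates}

Let $h=u-u_a$. Then
\begin{equation}\label{eq:h}
 i\pa_th+\Delta h=n_ah+mu_a+mh-F,\qquad (\pa_t^2-\Delta)m=\Delta\big(2\Re(\bar u_ah)+|h|^2\big).
\end{equation}
For integers $s\ge-1$, define
\[
 Z_s^2=\|\pa_th\|_{H^s}^2+\|m\|_{H^s}^2+\|\nabla m\|_{H^s}^2+\|\pa_tm\|_{H^s}^2,\qquad Y_s=Z_s+\|h\|_{H^{s+2}} .
\]

\begin{prop}\label{prop:high}
If $X\le1$ and $Y_2\le1$ on $[t_1,t_2]$, then $Y_s=O(t^\infty)$ on $[t_1,t_2]$ for every $s$.
\end{prop}

\begin{proof}
We have $h=v+\sum_k(e^{i\gamma_k}-1)u_k$ and $\pa_tm=\operatorname{div}\pa_t\xi$. Proposition~\ref{prop:energy} and \eqref{eq:h} therefore give $Y_{-1}=O(t^\infty)$. Fix $s\ge2$. By interpolation, $Y_{s-1}\les Y_s^{s/(s+1)}Y_{-1}^{1/(s+1)}$. Hence, for any fixed $C$ and $\varepsilon>0$,
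\begin{equation}\label{eq:interp}
 t^{-C}Y_{s-1}\le\varepsilon Y_s+O(t^\infty).
\end{equation}
The functions $h,\pa_th,m,\pa_tm$ are bounded in $L^\infty$ by $CY_2$. We estimate their products using
\begin{equation}\label{eq:moser}
 \|fg\|_{H^s}\les\|f\|_{L^\infty}\|g\|_{H^s}+\|g\|_{L^\infty}\|f\|_{H^s}.
\end{equation}

Viewed as an elliptic equation, the first equation in \eqref{eq:h} gives $\|h\|_{H^{s+2}}\les Z_s+t^{-C}Y_{s-1}+O(t^\infty)$. By \eqref{eq:interp},
\begin{equation}\label{eq:YZ}
 Y_s\les Z_s+O(t^\infty).
\end{equation}
Differentiating the same equation in time, we get
\[
 (i\pa_t+\Delta-n_a)\pa_th=u_a\pa_tm+h\,\pa_tn_a+m\,\pa_tu_a+\pa_t(mh)-\pa_tF .
\]
We perform the $H^s$ energy estimate for this equation and for the wave equation in \eqref{eq:h}. Since $n_a$ is real, it contributes only commutators, which are bounded by $t^{-C}Y_{s-1}$. The top-order coupling terms are $u_a\pa_x^b\pa_tm$ and $2\Re(\bar u_a\pa_x^b\Delta h)$ with $|b|=s$. They are $O(t^{-1}Y_s)$ in $L^2$, because $\|u_a\|_{L^\infty}\les t^{-1}$. The other linear terms are bounded by $t^{-C}Y_{s-1}$, and the quadratic terms by $CY_2Y_s$. Using \eqref{eq:interp} and \eqref{eq:YZ}, we obtain
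\[
 (Z_s^2)'\les Z_s\big(t^{-1}Y_s+t^{-C}Y_{s-1}+O(t^\infty)\big)\le C_st^{-1}Z_s^2+O(t^\infty).
\]
At the initial time, $Z_s(t_1)=\|F(t_1)\|_{H^s}=O(t_1^\infty)$. Gr\"onwall's inequality gives $Z_s=O(t^\infty)$ as before, and \eqref{eq:YZ} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $T\le t_0$ so small that the bounds in Propositions~\ref{prop:energy} and \ref{prop:high} give $X,Y_2\le\frac12$ for $t\le T$, and that $\|F(t)\|_{H^2}\le\frac12$ for $t\le T$. This choice is independent of $t_1$. By continuity and Lemma~\ref{lem:lwp}, the solution with data \eqref{eq:data} exists on $[t_1,T]$, and both propositions hold there.

By the equations, each time derivative of $(u,n)$ is bounded in each $H^s$ on compact subintervals of $(0,T]$, uniformly in $t_1$. Along a sequence $t_1\to0$, the solutions therefore converge in $C^\infty_{\rm loc}$ to a solution $(u,n)\in C^\infty((0,T];H^\infty)$. By lower semicontinuity of the norms,
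\begin{equation}\label{eq:final}
 \|u-u_a\|_{H^s}+\|n-n_a\|_{H^s}=O(t^\infty)\qquad\text{for every }s .
\end{equation}
On $\R^3$, the bound on $\pa_t\xi$ also gives
\begin{equation}\label{eq:final2}
 \|\pa_tn-\pa_tn_a\|_{\dot H^{-1}}=O(t^\infty).
\end{equation}
Since $\pa_tn_a(t)\in C_c^\infty\subset\dot H^{-1}(\R^3)$, the energy is finite.

The required solution is $(\bar u,n)(T-t)$, with $\vartheta_k(t)=-\theta_k(T-t)$. The limits \eqref{eq:conv} follow from \eqref{eq:final} and Proposition~\ref{prop:app}. Outside the balls $B(x_k,2r_0)$ we have $(u_a,n_a)=(u_0,n_0)$, which gives the convergence to $(u_*,n_*)$. The rates and the concentration of mass follow from \eqref{eq:conv}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\DD=\R^3$, $K=1$ and $x_1=0$. If $u_*,n_*$ are radial, then so is the approximate solution. By uniqueness in Lemma~\ref{lem:lwp}, so is the solution constructed above. The first claim follows by taking $u_*=n_*=0$ and a profile of mass $M$.

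For the second claim, fix a profile, $r_0=\frac1{10}$, and the corresponding pair $(u_1,n_1)$. Let $u_*,n_*$ be radial and supported in $1\le|x|\le2$. We again place the singularity at $t=0$. By Proposition~\ref{prop:app}(iii),
\[
 \|\pa_tn_1\|_{\dot H^{-1}}\les\|\pa_tn_1\|_{L^{6/5}}\les\lam^{-1},\qquad\text{while}\qquad \|\pa_tn_0\|_{\dot H^{-1}}\les t .
\]
The cross term in the energy is therefore $O(\lam^{1/2})$. By \eqref{eq:final}, \eqref{eq:final2} and the disjointness of the supports, as $t\to0$,
\[
 \mathsf E(u,n)=\mathsf E(u_1,n_1)(t)+e_*+o(1),\qquad e_*=\int|\nabla u_*|^2+n_*|u_*|^2+\tfrac12n_*^2 .
\]
The left side is constant in time. Hence $\mathsf E(u_1,n_1)(t)$ has a limit $e_1$, which does not depend on $(u_*,n_*)$, and $\mathsf E(u,n)=e_1+e_*$. As the amplitude of $u_*$ grows, $e_*\to+\infty$ if $n_*=0$, and $e_*\to-\infty$ if $n_*=-|u_*|^2$. Since $e_*=0$ at zero amplitude, $e_*$ takes every real value.
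\end{proof}

\appendix

\section{Basic estimates}\label{app}

\begin{lem}\label{lem:L}
Let $(\om,P,N)$ be admissible and $L=-\Delta+\om+N$. Then $\ker L=\CC P$, and there are $c,C>0$ such that
\[
 \ip{Lf}f\ge c\|f\|_{H^1}^2-C|\ip fP|^2,\qquad f\in H^1(\R^3;\CC).
\]
The operator $\cR=L^{-1}\Pi$ is bounded from $L^2$ to $H^2$, is continuous on the Schwartz space, and preserves $\cS$.
\end{lem}

\begin{proof}
Since $N\to0$ at infinity, the essential spectrum of $L$ is $[\om,\infty)$. Since $P>0$ and $LP=0$, we have $\ip{Lf}f=\int P^2|\nabla(f/P)|^2$. Thus $L\ge0$, its kernel is $\CC P$, and it has a spectral gap on $P^\perp$. Together with the boundedness of $N$, this gives the coercivity and the $H^2$ bound.

Write $N=N^{(1)}+N^{(2)}$, where $N^{(1)}$ has compact support and $|N^{(2)}|\le\om/4$. For $f=\cR g$, we have
\[
 (-\Delta+\om+N^{(2)})f=\Pi g-N^{(1)}f .
\]
Test this equation with $\psi^2f$, where $\psi=\min\{(R^2+|y|^2)^{\ell/2},b\}$ and $R=R(\ell)$ is so large that $|\nabla\psi|^2\le\om\psi^2/4$. We get $\|\psi f\|\les\|\psi\Pi g\|+\|\psi N^{(1)}f\|$. Letting $b\to\infty$ bounds every polynomially weighted $L^2$ norm of $f$ by Schwartz seminorms of $g$. Interior elliptic estimates give the same for the derivatives of $f$. Finally, $\cR$ commutes with rotations, and analyticity near $0$ follows from analytic elliptic regularity.
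\end{proof}

The next lemma uses the reformulation of \eqref{eq:Z} from \cite{OT}.

\begin{lem}\label{lem:lwp}
For data $(u,n,\pa_tn)\in H^\infty(\DD)$, the system \eqref{eq:Z} has a unique local solution that is smooth in time with values in $H^\infty$. It continues as long as $\|u\|_{H^2}+\|\pa_tu\|_{H^2}+\|n\|_{H^3}+\|\pa_tn\|_{H^2}$ stays bounded.
\end{lem}

\begin{proof}
Consider the system
\[
 \pa_tu=f,\qquad i\pa_tf+\Delta f=nf+u\,\pa_tn,\qquad (\pa_t^2-\Delta)n=\Delta|\hat u|^2,\qquad \hat u=(1-\Delta)^{-1}\big(if+(1-n)u\big),
\]
with $f=i(\Delta u-nu)$ at the initial time. For $s\ge2$, this is a semilinear system for
\[
 (u,f,n,\pa_tn)\in H^s\times H^s\times H^{s+1}\times H^s
\]
with a locally Lipschitz nonlinearity. The contraction principle gives a unique local solution. By \eqref{eq:moser}, the norm for any $s$ stays finite as long as the norm for $s=2$ is bounded. The quantity $if+\Delta u-nu$ vanishes initially and has zero time derivative. Hence $\hat u=u$, and $(u,n)$ solves \eqref{eq:Z}. Conversely, every smooth solution of \eqref{eq:Z} solves this system, which gives uniqueness.
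\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} J. Bourgain and J. Colliander, \emph{On wellposedness of the Zakharov system}, Int. Math. Res. Not. (1996).

\bibitem{BZS} O. B. Budneva, V. E. Zakharov and V. S. Synakh, \emph{Certain models for wave collapse}, Sov. J. Plasma Phys. 1 (1975).

\bibitem{Ch1} J. Chen, \emph{Asymptotically self-similar blowup for 3D incompressible Euler with $C^{1,1/3-}$ velocity I: $C^\infty$ 1D limiting profiles}, arXiv:2605.15149 (2026).

\bibitem{Ch2} J. Chen, \emph{Asymptotically self-similar blowup for 3D incompressible Euler with $C^{1,1/3-}$ velocity II: 3D profiles, blowup, and limiting behavior}, arXiv:2605.15130 (2026).

\bibitem{CCS} J. Colliander, M. Czubak and C. Sulem, \emph{Lower bound for the rate of blow-up of singular solutions of the Zakharov system in $\R^3$}, J. Hyperbolic Differ. Equ. 10 (2013).

\bibitem{GTV} J. Ginibre, Y. Tsutsumi and G. Velo, \emph{On the Cauchy problem for the Zakharov system}, J. Funct. Anal. 151 (1997).

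\bibitem{GM} L. Glangetas and F. Merle, \emph{Existence of self-similar blow-up solutions for Zakharov equation in dimension two. Part I}, Comm. Math. Phys. 160 (1994).

\bibitem{GNW} Z. Guo, K. Nakanishi and S. Wang, \emph{Global dynamics below the ground state energy for the Zakharov system in the 3D radial case}, Adv. Math. 238 (2013).

\bibitem{Kic} S. Kichenassamy, \emph{Fuchsian Reduction}, Birkh\"auser, 2007.

\bibitem{KM} N. Kishimoto and M. Maeda, \emph{Construction of blow-up solutions for Zakharov system on $\TT^2$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).

\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008).

\bibitem{KS} J. Krieger and T. Schmid, \emph{Finite time blow up for the energy critical Zakharov system I, II}, preprints (2024).

\bibitem{LPSSW} M. Landman, G. C. Papanicolaou, C. Sulem, P.-L. Sulem and X. P. Wang, \emph{Stability of isotropic self-similar dynamics for scalar-wave collapse}, Phys. Rev. A 46 (1992).

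\bibitem{Mas1} V. Masselin, \emph{A result on the blow-up rate for the Zakharov system in dimension 3}, SIAM J. Math. Anal. 33 (2001).

\bibitem{Mas2} V. Masselin, \emph{Existence of a solution for a system related to the singularity for the 3D Zakharov system}, Adv. Differential Equations 6 (2001).

\bibitem{Mer90} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).

\bibitem{Mer96} F. Merle, \emph{Blow-up results of virial type for Zakharov equations}, Comm. Math. Phys. 175 (1996).

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. 227 (2022).

\bibitem{OT} T. Ozawa and Y. Tsutsumi, \emph{Existence and smoothing effect of solutions for the Zakharov equations}, Publ. Res. Inst. Math. Sci. 28 (1992).

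\bibitem{RS} P. Rapha\"el and J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011).

\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757 (2026).

\bibitem{SS} C. Sulem and P.-L. Sulem, \emph{The Nonlinear Schr\"odinger Equation: Self-Focusing and Wave Collapse}, Springer, 1999.

\bibitem{Wei} M. I. Weinstein, \emph{Lyapunov stability of ground states of nonlinear dispersive evolution equations}, Comm. Pure Appl. Math. 39 (1986).

\bibitem{Yang} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, arXiv:2611.40675 (2026).

\bibitem{Zak} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Sov. Phys. JETP 35 (1972).

\bibitem{ZS} V. E. Zakharov and L. N. Shur, \emph{Self-similar regimes of wave collapse}, Sov. Phys. JETP 54 (1981).

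\end{thebibliography}

\end{document}
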